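# Polynomial-Time PIT from Uniform Hardness in Every Characteristic

Claude

*Autonomous unpublished manuscript*

## Abstract

Andrews, Kush and Tell (2025) derived polynomial identity tests (PIT) from functions that uniform arithmetic networks fail to compute on almost every input. Their test runs in polynomial time in characteristic zero. Over large finite fields it takes time $n^{\log^{(c)}n}$ and needs a lower bound against a stronger model.

We obtain polynomial time in characteristic zero and over all finite fields, from a weaker hypothesis. The hard function may be computed by a strongly uniform arithmetic *network* of any polynomial size, any degree, and depth $n^{k-\varepsilon}$. It needs to be hard only for networks with PIT gates that are printed in time $n^k$, and $k=1+\varepsilon$ is allowed. The same hypothesis with depth $n^{k+O(\varepsilon)}$ is necessary. This resolves three of their open problems.

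The main tool is a new hitting-set construction. It also shows that an explicit hard constant-variate polynomial yields polynomial-size hitting sets over every perfect field. Guo, Kumar, Saptharishi and Solomon proved this in characteristic zero.

## 1 Introduction

In polynomial identity testing we are given an arithmetic circuit of polynomial size and degree, and must decide deterministically whether it computes the zero polynomial. We ask which lower bounds give a polynomial-time algorithm, and how much of such a hypothesis is needed.

### 1.1 PIT versus lower bounds

Kabanets and Impagliazzo [KI04] showed that exponential arithmetic circuit lower bounds give quasipolynomial-time PIT. Guo, Kumar, Saptharishi and Solomon [GKSS22] reached polynomial time from a hard constant-variate polynomial, in characteristic zero. In positive characteristic, the best bound we know from that hypothesis is $n^{\exp(\exp(O(\log^* n)))}$. It is due to Andrews [And20], who used the bootstrapping of [AGS19, KST19].

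Andrews, Kush and Tell [AKT25], building on the Boolean result of Chen and Tell [CT21], replaced circuit lower bounds by lower bounds against *uniform* computation. Their model is the arithmetic network, a circuit that can also branch on zero tests. They assume a function that every small uniform network with PIT gates gets wrong on all but finitely many inputs, and they show that a hypothesis of this kind is necessary.

Several gaps remained. The sufficient hypothesis asks for a hard low-degree circuit, whereas the necessary one provides only a hard network. In characteristic zero, the hard circuit must have size at most $n^{k^2}$ when the adversary has size $n^k$. Over finite fields, the algorithm is superpolynomial and the adversary may use randomness freely, rather than only through PIT gates. (For small characteristic, [AKT25, Appendix B] gives a polynomial-time Boolean algorithm, still assuming hardness for randomized networks.)

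**Our contributions.** We close these gaps. What separates our sufficient hypothesis from a necessary one is a factor $n^{O(\varepsilon)}$ in the depth of the hard function.

### 1.2 Result statements

**Theorem 1.1** (hardness implies PIT; informal, see Theorem 7.2). *Let $\mathbb F$ have characteristic zero or be finite, possibly growing with the input length. Let $\varepsilon>0$ and $k\ge1+\varepsilon$. Suppose that a strongly uniform family of networks of polynomial size and depth $n^{k-\varepsilon}$ is hard, on all but finitely many inputs, for networks that are printed in time $n^k$ and have PIT gates of fan-in $n^\varepsilon$. Then uniform networks of polynomial size solve PIT over $\mathbb F$.*

Circuits of polynomial size and degree can be given depth $O(\log^2n)$, so the hard functions of [AKT25] are a special case. Remark 7.3 compares the formal conventions.

| | Fields | Hard function | Adversary | Time for PIT |
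|---|---|---|---|---|
| [AKT25] | characteristic 0 | circuits of size and degree $n^{k^2}$ | PIT gates, size $n^k$, large $k$ | polynomial |
| [AKT25] | finite, of size $n^{\omega(1)}$ | circuits of polynomial size and degree | randomized, size $n^k$, large $k$ | $n^{\log^{(c)}n}$ |
| Theorem 1.1, $k=1+\varepsilon$ | characteristic 0, or any finite field | networks of polynomial size and depth $n$ | PIT gates, time $n^{1+\varepsilon}$ | polynomial |

The theorem resolves the first, second and fourth problems in [AKT25, Section 8]. For the first problem alone, which is to remove the bound $n^{k^2}$, it is enough to pad the input to their generator. The new work concerns positive characteristic and hard networks.

**Theorem 1.2** (PIT implies hardness; informal, see Theorem 7.1). *If uniform networks of polynomial size solve PIT over $\mathbb F$, then the hypothesis of Theorem 1.1 holds with depth $n^{k+O(\varepsilon)}$ in place of $n^{k-\varepsilon}$.*

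Thus, for one class of hard functions and one class of adversaries,

$$\text{hardness at depth }n^{k-\varepsilon}\ \Longrightarrow\ \text{polynomial-time PIT}\ \Longrightarrow\ \text{hardness at depth }n^{k+O(\varepsilon)}.$$

We do not prove an equivalence. The left side asserts a speedup from parallelism, which the right side does not.

The construction behind Theorem 1.1 also has a black-box consequence.

**Theorem 1.3** (hitting sets in every characteristic; informal, see Theorem 7.4). *Over any perfect field, an explicit family of constant-variate polynomials of degree $e$ that require circuits of size $e^{\Omega(1)}$ yields explicit hitting sets of size $\mathrm{poly}(s)$ for circuits of size and degree $s$.*

This removes the restriction on the characteristic in [GKSS22] and the superpolynomial loss in [And20].

**Organization.** Section 2 outlines the proofs and Section 3 fixes the model. Sections 4 and 5 develop the two components, and Section 6 combines them. Section 7 proves the main results.

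## 2 Technical overview

We use the framework of [CT21, AKT25]. The computation of the hard function is encoded as a sequence of constant-variate polynomials, each easy to compute from its predecessors, as in [GKR15]. We test the input circuit $D$ on a set of points derived from each polynomial. If $D$ is nonzero and vanishes on all these points, we use it to compress the polynomials one after another. This computes the hard function too quickly.

### 2.1 Compressing a polynomial

Let $f$ have $m$ variables and degree below $d$. We need a circuit for $f$ of size $d^c$, with $c$ independent of $m$.

Suppose we want to compute $d^2$ restrictions of $f$ to its first $j$ variables. By interpolation, it suffices to compute $d^3$ restrictions to $j-1$ variables. Pass a curve through the corresponding $d^3$ points, and restrict $f$ at $d^5$ points of the curve. The result is a Reed–Solomon codeword whose symbols are polynomials, and any $d^4$ symbols determine it.

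Now apply the Nisan–Wigderson generator [NW94] to this codeword, with a *Boolean* seed of length $O(\log d)$. If $D$ vanishes on all resulting tuples, then $d^4$ symbols are roots of polynomials built from $D$ and only $d^2$ symbols. So we again need $d^2$ restrictions, now with one variable fewer. We cannot tell in advance which symbols are needed, but there are only $d^{O(1)}$ possibilities per level. The hitting set tries all $d^{O(m)}$ of them.

All roots are expanded around one base point, so the costs of the levels add. All roots at a level are also found in parallel. In characteristic $p$, root finding returns a $q$-th power, where $q$ is a power of $p$ with $q\le\deg D$. We therefore accumulate only the power $q^m$. Removing it costs $q^{O(m^2)}$, which is affordable after padding.

**Origins of the ideas.** The hybrid argument followed by root finding is from [KI04, Kal89]. Additive-cost lifting around one point appears in [GKSS22], and the removal of $p$-th powers in few variables is from [And20]. Coding before applying designs goes back to [STV01], and recursing on their reconstruction to [ISW06]. Curves through earlier evaluation points are used in [SU05] and, in a form close to ours, in [FS13]. Chen, Lu, Oliveira, Ren and Santhanam [CLORS23] improved the Boolean theorem of [CT21] by replacing its inner generator. The new step here is to decode a codeword of polynomials from erasures, one variable at a time.

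### 2.2 Encoding zero tests

A layer of zero tests is not a polynomial function of the previous layer. However, consider the polynomial whose roots are the values in that layer. Once we know its lowest nonzero coefficient, one interpolating polynomial inverts all the nonzero values at once. PIT gates can locate this coefficient in the compressed coefficient table.

## 3 Preliminaries

Logarithms are in base two.

### 3.1 Fields, circuits and networks

Let $\mathcal K$ be any class of fields, each finite or of characteristic zero. It may consist of a single field. Let $\mathcal K_s$ contain the members that have characteristic zero or at most $2^s$ elements.

Each finite field comes with a generator $\theta$ over its prime field. In characteristic $p$, put $\alpha_u=\sum_i u_i\theta^i$, where the $u_i$ are the base-$p$ digits of $u$. In characteristic zero, put $\theta=0$ and $\alpha_u=u$. The $\alpha_u$ with $u<|\mathbb F|$ are distinct. Write $G_t=\{\alpha_0,\dots,\alpha_{t-1}\}$.

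Circuits have fan-in two and arbitrary constants. A *description* of a circuit is its graph, given in bits, together with its list of constants.

A *network* [vzG86] has gates $+,-,\times,\div$, zero tests, Boolean gates, and selection gates that choose between two field values according to a bit. We set $a/0=0$. Its only constants are $0,1,\theta$, so one network makes sense over all of $\mathcal K$. Its *degree* is the largest degree of a rational function computed at a gate, over all settings of the selections.

Fix a polynomial-time constructible family of constant-free universal circuits $U_s(y,\Lambda)$. The circuit $U_s$ has at most $s$ variables $y$, at most $s$ parameters $\Lambda$, size and degree at most $s$, and depth $O(\log^2s)$. Every polynomial of circuit size and degree $s^{\Omega(1)}$ equals $U_s(\cdot,\Lambda)$ for some $\Lambda$ [Raz10, VSBR83]. A family of networks *solves PIT over $\mathcal K$* if its $s$-th member decides whether $U_s(\cdot,\Lambda)=0$, for all $\mathbb F\in\mathcal K_s$ and $\Lambda\in\mathbb F^s$.

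A *PIT gate* of fan-in $t$ reads a circuit description of length $t$. It reports whether all coefficients of degree at most $t$ vanish. Uniform networks of polynomial size can homogenize circuits and convert between descriptions and parameter vectors $\Lambda$ [AKT25, Appendices A.1 and A.2]. Hence the choice of encoding is immaterial.

### 3.2 Uniformity and hardness

A family is *$T$-time uniform* if a Turing machine prints its $n$-th member in $T(n)$ steps. It is *uniform* if $T$ is a polynomial.

**Definition 3.1.** A family $\{N_n\}$ of networks with $n$ inputs and $n$ outputs is *strongly uniform* if the following hold.

1. $N_n$ is layered, with copy gates allowed and bits represented by $0,1\in\mathbb F$. Layer $0$ holds the inputs, then $1$ and $\theta$, then zeros. The outputs are the first $n$ gates of the last layer.
2. From $n$, in time $\mathrm{polylog}(n)$, one can compute the depth $\Delta(n)$ and print a Boolean formula. The formula decides whether a given gate in a given layer has a given type and a given ordered triple of children. Dummy children are used when the fan-in is below three.

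**Definition 3.2.** The family $\{N_n\}$ is *$(T,t)$-hard over $\mathcal K$* if the following holds for every $T$-time-uniform family $\{R_n\}$ of networks with PIT gates of fan-in at most $t(n)$. For all large $n$, all $\mathbb F\in\mathcal K_{t(n)}$ and all $x\in\mathbb F^n$, we have $R_n(x)\ne N_n(x)$.

### 3.3 Procedures

A *procedure* is a Boolean algorithm with additional registers for field elements. It may copy them, test them for zero, apply field operations and, when stated, make PIT queries.

A procedure of time $t$ becomes a network printable in time $\mathrm{poly}(t)$: unroll the Boolean control and fetch operands through selection gates. Suppose the field operations occur in $\lambda$ parallel *rounds*. Then the operands of each round can be selected from earlier rounds, so the network has degree $2^{O(\lambda)}$. Evaluating a described circuit of depth $\lambda$ takes $\lambda$ rounds.

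We use three standard facts.

* **Non-roots.** Given a circuit for a nonzero polynomial of degree below $t\le|\mathbb F|$, PIT queries find a non-root with coordinates in $G_t$. Fix one variable at a time.
* **Characteristic and roots.** Zero tests reveal the characteristic $p$ if it is at most a given bound. When $|\mathbb F|\le2^s$, a $p$-th root is found by iterating $a\mapsto a^p$ at most $s$ times, until the starting value returns.
* **Small fields.** A procedure detects that $|\mathbb F|<t$ by finding a repetition among $\alpha_0,\dots,\alpha_{t-1}$. It can then find by brute force an extension of size between $t$ and $t^2$, and simulate it with overhead $\mathrm{poly}(t)$. A PIT query over the extension becomes one query over $\mathbb F$ for each coordinate in a basis.

## 4 Polynomial decompositions for arithmetic networks

Fix a strongly uniform family $\{N_n\}$ of size at most $n^K$, and an input $x$. Let $W$ be the least power of two with $W\ge n^K$. Let $h=n^{\Theta(1)}$ be a power of two, and let $m_0$ be a constant with $h^{m_0}\ge4W^2$. Assume $|\mathbb F|\ge h$.

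A *table* is a function $X:G_h^{m_0}\to\mathbb F$. We identify its indices with bit strings, which are long enough to encode two integers in $[0,W]$. Unused entries are zero. Let $\widehat X$ be the polynomial of individual degree below $h$ that extends $X$. Let $\mathrm{val}_i$ be the table of values in layer $i$ of $N_n(x)$.

### 4.1 Reducing a layer to table operations

We allow the all-ones table and three operations.

* **(B)** For a Boolean formula $\Phi$, form $Z(v)=\sum_{y,y'}\Phi(v,y,y')X(y)Y(y')$.
* **(L)** Form a linear combination of two tables.
* **(F)** Return the index and value of the first nonzero entry of a table.

Operation (B) includes pointwise products, rearrangements of entries, and the creation of $0/1$ tables defined by formulas.

**Lemma 4.1.** *The table $\mathrm{val}_i$ is obtained from $\mathrm{val}_{i-1}$ by $O(\log n)$ operations. The formulas are printed in time $\mathrm{polylog}(n)$ from $n$, $i$ and the indices returned by (F). The scalars are $0$, $\pm1$, or inverses of values returned by (F).*

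*Proof.* The wiring formula lets (B) collect, for each gate type, its indicator table and the tables of its first, second and third operands. To collect an operand, put its index in $y$, put the other two children in $y'$, and take $X=\mathrm{val}_{i-1}$ and $Y=1$.

Write $a^\dagger=1/a$ for $a\ne0$, and $0^\dagger=0$. Every gate is a fixed polynomial in its operands and their images under $\dagger$. For example, division is $ab^\dagger$, a zero test is $1-aa^\dagger$, and selection is $(1-a)b+ab'$. It therefore suffices to apply $\dagger$ to all entries $X(0),\dots,X(W-1)$ of a table.

First compute the coefficients of $\chi(\xi)=\prod_{g<W}(\xi-X(g))$ by a product tree. Start with $M_0(g,0)=-X(g)$ and $M_0(g,1)=1$, and apply $\log W$ operations
$$M_{k+1}(g,e)=\sum_{e'+e''=e}M_k(2g,e')\,M_k(2g+1,e'').$$
Operation (F) finds $e_0$ and $\nu\neq0$ with $\chi(\xi)=\nu\xi^{e_0}(1+\xi\psi(\xi))$. A shift and a scaling give the coefficient table of $\psi$.

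Next compute the powers $X(g)^e$ for $e\le W$. Start with $Y_0(g,0)=1$ and $Y_0(g,1)=X(g)$, and apply
$$Y_{k+1}(g,e)=Y_k(g,\lfloor e/2\rfloor)\,Y_k(g,\lceil e/2\rceil)\qquad(e\le2^{k+1}).$$
One more operation (B) gives the table of values $\psi(X(g))$.

If $X(g)\neq0$, then $\chi(X(g))=0$ implies $\psi(X(g))=-1/X(g)$. Hence $X(g)^\dagger=X(g)\,\psi(X(g))^2$ for every $g$.

Apart from the wiring formula, all index conditions above are additions and comparisons of $O(\log n)$-bit integers. These have formulas of size $\mathrm{polylog}(n)$. ∎

### 4.2 The decomposition

Put $m=4m_0$ and $d=h^2$. For an operation (B), balance $\Phi$ to depth $O(\log\log n)$ and arithmetize it. Replace each input bit by the univariate polynomial of degree below $h$ that extracts this bit from an element of $G_h$. The result $\widetilde\Phi$ agrees with $\Phi$ on the grid and has degree $h\cdot\mathrm{polylog}(n)$.

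Let $\mathrm{eq}(z,v)$ be the extension, of individual degree below $h$, of the equality predicate on $G_h^{m_0}$. Define
$$F_0(z,v,y,y')=\mathrm{eq}(z,v)\,\widetilde\Phi(v,y,y')\,\widehat X(y)\,\widehat Y(y').$$
For $k<3m_0$, obtain $F_{k+1}$ by summing $F_k$ over all values in $G_h$ of its last variable. The polynomial $F_{3m_0}(z)$ has individual degree below $h$ and agrees with $Z$ on the grid. Thus $F_{3m_0}=\widehat Z$.

The *decomposition* of $N_n(x)$ consists of these polynomials for every operation (B), and of the extension of the result of every operation (L). For large $n$, all have degree below $d$. We regard them all as $m$-variate.

## 5 A hitting set for every characteristic

In this section $d\ge2$ is a power of two and $s,m\le d$. The field $\mathbb F$ is perfect, and $\alpha_0,\alpha_1,\dots$ are any $d^8$ distinct elements of it. In characteristic $p$, let $q$ be the largest power of $p$ that is at most $s$, possibly $1$. In characteristic zero, let $q=1$. We assume
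$$q^{m^2}\le d.$$

**Theorem 5.1.** *There is an absolute constant $c$ with the following property. To every $f\in\mathbb F[z_1,\dots,z_m]$ of degree below $d$ we can associate a set $\mathcal H(f)\subseteq\mathbb F^s$ such that:*

1. ***(Generator.)*** *A procedure computes $\mathcal H(f)$ from the coefficients of $f$ in time $d^{O(m)}$.*
2. ***(Reconstruction.)*** *Suppose a nonzero $D(y_1,\dots,y_s)$ of size and degree at most $s$ vanishes on $\mathcal H(f)$. Then $f$ has a circuit of size at most $d^c$. Given $D$ and any circuit $C$ for $f$, a procedure with PIT queries and $p$-th roots finds such a circuit in time $\mathrm{poly}(d,|C|)$.*

*Suppose in addition that the characteristic is zero, $\alpha_u=u$, $m=O(1)$, and $D$ has depth $O(\log^2d)$. Then the output has depth $O(\log^3d)$, and the procedure uses $O(\mathrm{depth}(C)+\log^2d)$ rounds.*

The size of the output does not depend on $C$. This is what allows the theorem to be applied repeatedly.

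### 5.1 The construction

Let $\mu=5\log d$ and $\ell=2^{10}\mu$. Choose sets $S_1,\dots,S_s\subseteq[\ell]$ of size $\mu$ with pairwise intersections at most $\log d$. They can be found greedily in time $d^{O(1)}$, among the graphs of functions $[\mu]\to[2^{10}]$. Indeed, each chosen function excludes at most a fraction $2^\mu2^{-10\mu/5}=2^{-\mu}$ of the candidates, and $s<2^\mu$.

Identify $\{0,1\}^\mu$ with the integers below $d^5$. A *choice* is a pair $(i,\tau)$ with $i\in[s]$ and $\tau\in\{0,1\}^{[\ell]\setminus S_i}$. Define
$$B(i,\tau)=\{\sigma|_{S_k}:\ k<i,\ \sigma\in\{0,1\}^\ell\text{ extends }\tau\}.$$
Each $k$ contributes at most $d$ indices, so $|B(i,\tau)|\le d^2$. Add the smallest unused indices until the size is exactly $d^2$.

**Construction 5.2.** We define a tree. A node at level $j$ is a list $A$ of $d^2$ points of $\mathbb F^{m-j}$, with repetitions allowed. The root has level $m$ and consists of copies of the empty point.

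For a node $A$ at level $j\ge1$, let $\gamma_A:\mathbb F\to\mathbb F^{m-j+1}$ be the curve of degree below $d^3$ that maps $\alpha_0,\dots,\alpha_{d^3-1}$ to the points $(\eta,b)$ with $\eta\in G_d$ and $b\in A$, in a fixed order. For each choice $(i,\tau)$, the node has the child
$$\bigl(\gamma_A(\alpha_u)\bigr)_{u\in B(i,\tau)}$$
at level $j-1$. For $u<d^5$, define
$$g_{A,u}(z_1,\dots,z_{j-1})=f\bigl(z_1,\dots,z_{j-1},\gamma_A(\alpha_u)\bigr).$$
The set $\mathcal H(f)$ consists of the points
$$\bigl(g_{A,\sigma|_{S_1}}(v),\dots,g_{A,\sigma|_{S_s}}(v)\bigr),$$
over all nodes $A$ at levels $j\ge1$, all $\sigma\in\{0,1\}^\ell$, and all $v\in G_{d^2}^{\,j-1}$.

The tree has depth $m$ and branching $d^{O(1)}$. This proves the first part of Theorem 5.1.

### 5.2 Lifting a root

Let $\mathfrak m$ be the ideal $\langle z_1,\dots,z_m\rangle$ of $\mathbb F[z]$. The next lemma is a form of Newton iteration for multiple roots.

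**Lemma 5.3.** *Let $P,V\in\mathbb F[z][y]$ satisfy $P=(y-w)^rV$ and $\deg_yP\le s$. Suppose $r\ge1$, $w\in\mathfrak m$, and $V(0)\equiv v\pmod{\mathfrak m}$ for a nonzero $v\in\mathbb F$. Given $r$, $v$ and $L$, one can construct in time $\mathrm{poly}(s,L)$ a circuit of depth $O(\log^2(sL))$ with the following property. On inputs congruent modulo $\mathfrak m^L$ to the coefficients of $P$, its output is congruent to $w^q$.*

*Proof.* Write $r=q_0r_0$, where $q_0$ is a power of $p$ and $p\nmid r_0$. In characteristic zero, take $q_0=1$. Since $r\le s$, the number $q_0$ divides $q$. Put $w_0=w^{q_0}$.

For a polynomial $Y$ in $y$, let $Y_0$ be the polynomial whose $k$-th coefficient is the coefficient of $y^{kq_0}$ in $Y$. Since $(y-w)^r=(y^{q_0}-w_0)^{r_0}$, we have
$$P_0=(y-w_0)^{r_0}V_0,\qquad V_0(0)=V(0).$$
Let $R(y)$ be the coefficient of $\xi^{r_0-1}$ in $P_0(y+\xi)$. Its coefficients are integer multiples of coefficients of $P$. Expanding the product gives
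$$R=(y-w_0)J,\qquad J\equiv r_0V_0\pmod{y-w_0}.$$
Thus $J(0)\equiv\nu\pmod{\mathfrak m}$, where $\nu=r_0v\neq0$.

Work in $\mathbb F[z]/\mathfrak m^L$. For $x\in\mathfrak m$, the element $R'(x)=J(x)+(x-w_0)J'(x)$ has constant term $\nu$. Its inverse is therefore
$$\nu^{-1}\sum_{k<L}\bigl(1-R'(x)/\nu\bigr)^k,$$
and
$$x-\frac{R(x)}{R'(x)}-w_0=(x-w_0)^2\,\frac{J'(x)}{R'(x)}.$$
Starting from $x=0$, we reach $w_0$ after $\lceil\log L\rceil$ Newton steps. Each step is a division-free circuit of size $\mathrm{poly}(s,L)$ and depth $O(\log(sL))$. Finally, raise the result to the power $q/q_0$. ∎

### 5.3 The reconstruction procedure

We prove the second part of Theorem 5.1. For every node $A$ and seed $\sigma$, the polynomial $D(g_{A,\sigma|_{S_1}},\dots,g_{A,\sigma|_{S_s}})$ has degree below $d^2$ and vanishes on a grid of side $d^2$. It is therefore zero.

**Step 1: choosing a branch.** We construct a path $A_m,\dots,A_0$ from the root. Suppose $A_j$ has been chosen, and write $g_u=g_{A_j,u}$.

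For a seed $\sigma$, let $i(\sigma)$ be the least $i$ such that
$$D(g_{\sigma|_{S_1}},\dots,g_{\sigma|_{S_i}},y_{i+1},\dots,y_s)=0.$$
Since $D\ne0$, we have $1\le i(\sigma)\le s$. By averaging, there is a choice $(i,\tau)$ such that at least $2^\mu/s\ge d^4$ extensions $\sigma$ of $\tau$ have $i(\sigma)=i$. Distinct extensions give distinct indices $u=\sigma|_{S_i}$. Let $I_j$ consist of $d^4$ of these indices, and let $A_{j-1}$ be the child given by $(i,\tau)$.

Fix $u\in I_j$ and its seed $\sigma$, and put $b_k=g_{\sigma|_{S_k}}$ for $k<i$. By the definition of $B(i,\tau)$, each $b_k$ equals $f(z_1,\dots,z_{j-1},b)$ for some $b\in A_{j-1}$. Expand
$$D(b_1,\dots,b_{i-1},g_u+y,y_{i+1},\dots,y_s)=\sum_{k\ge r}E_k\,y^k,\qquad E_r\ne0. \tag{5.1}$$
The left side is nonzero by the minimality of $i$, and it vanishes at $y=0$. Hence $1\le r\le s$. The integer $r$ and the polynomials $E_k(z,y_{i+1},\dots,y_s)$ depend on $j$ and $u$.

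**Step 2: choosing a base point.** Multiply the polynomials $E_r$ over all $j$ and all $u\in I_j$. There are at most $md^4\le d^5$ factors, each of degree at most $d^2$. The product is nonzero, so it has a non-root $(a,\beta)\in G_{d^8}^m\times G_{d^8}^s$. We use this one point at every level.

**Step 3: climbing the branch.** Put $Q=q^m$ and $L=dQ\le d^2$.

**Claim 5.4.** *For $0\le j\le m$, there is a circuit $\Gamma_j$ whose outputs are congruent modulo $\mathfrak m^L$ to*
$$f(a_1+z_1,\dots,a_j+z_j,b)^{q^j}\qquad(b\in A_j).$$
*The circuit $\Gamma_0$ has size $d^2$, and $\Gamma_j$ adds $d^{O(1)}$ gates to one copy of $\Gamma_{j-1}$.*

*Proof.* For $j=0$, the outputs are the constants $f(b)$.

Let $j\ge1$, fix $u\in I_j$, and put $w=g_u(a+z)-g_u(a)\in\mathfrak m$. In (5.1), substitute $a+z$ for $z$, $\beta_k$ for $y_k$, and $y-w$ for $y$. This gives
$$D\bigl(b_1(a+z),\dots,b_{i-1}(a+z),\,g_u(a)+y,\,\beta_{i+1},\dots,\beta_s\bigr)=(y-w)^rV(y),$$
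where $V(0)\equiv E_r(a,\beta)\neq0\pmod{\mathfrak m}$.

Let $\phi$ be the ring endomorphism of $\mathbb F[z]$ that raises each element to the power $q^{j-1}$. Apply it to the coefficients of this identity in $y$. We obtain
$$D^\phi\bigl(\phi(b_1(a+z)),\dots,\phi(b_{i-1}(a+z)),\,\phi(g_u(a))+y,\,\phi(\beta_{i+1}),\dots,\phi(\beta_s)\bigr)=(y-\phi(w))^rV^\phi(y),$$
where $D^\phi$ is the circuit $D$ with $\phi$ applied to its constants.

Modulo $\mathfrak m^L$, the first $i-1$ arguments are outputs of $\Gamma_{j-1}$. So $s+1$ copies of $D^\phi$ and interpolation in $y$ give the coefficients of the left side modulo $\mathfrak m^L$. Lemma 5.3 then gives $\phi(w)^q=w^{q^j}$. Adding the constant $g_u(a)^{q^j}$ gives $g_u(a+z)^{q^j}$. Do this for all $u\in I_j$ in parallel.

The polynomial $f(z_1,\dots,z_{j-1},\gamma_{A_j}(\xi))$ has degree below $d^4$ in $\xi$. It is therefore determined by its values $g_u$ for $u\in I_j$. The curve passes through every point $(\eta,b)$ with $\eta\in G_d$ and $b\in A_j$. Interpolating first along the curve and then in $z_j$, we get
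$$f(z_1,\dots,z_j,b)=\sum_{u\in I_j}\lambda_{b,u}(z_j)\,g_u(z_1,\dots,z_{j-1}).$$
Here the $\lambda_{b,u}$ are explicit polynomials of degree below $d$, built from Lagrange coefficients. Shift this identity by $a$ and raise it to the power $q^j$, which is an additive operation. The required outputs now cost $d^{O(1)}$ further gates. ∎

**Step 4: removing the error and the power.** Write $f(a+z)=\sum_ec_ez^e$. The circuit $\Gamma_m$ has size $d^{O(1)}$, and its output is congruent modulo $\mathfrak m^L$ to $\sum_ec_e^Qz^{Qe}$. The latter polynomial has degree below $L$.

Run $\Gamma_m$ on the inputs $\xi z_1,\dots,\xi z_m$ in the ring
$$\mathbb F[x_1,\dots,x_m][\xi,z_1,\dots,z_m]\big/\langle\xi^L,\ z_1^Q-x_1,\dots,z_m^Q-x_m\rangle .$$
This ring is free over $\mathbb F[x]$, with basis $\xi^kz^e$ for $k<L$ and $e\in\{0,\dots,Q-1\}^m$. Its rank is $LQ^m\le d^3$. Its structure constants are zero or multilinear monomials in $x$. Each ring operation can thus be simulated on coordinates by $d^{O(1)}$ gates, in depth $O(\log d)$.

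The error terms vanish in this ring, so the output is exactly $\sum_ec_e^Q\xi^{Q|e|}x^e$. Summing the coordinates of $1,\xi,\dots,\xi^{L-1}$ gives a circuit for $\sum_ec_e^Qx^e$. Replace every constant in it by its $Q$-th root. Since this is a field automorphism, the new circuit computes $\sum_ec_ex^e=f(a+x)$. Shifting back gives a circuit for $f$ of size at most $d^c$, for an absolute constant $c$.

**Step 5: implementation.** The procedure visits only one branch of the tree. At each node on it, substituting constants into $C$ gives circuits for all $g_u$. PIT queries determine $i(\sigma)$ for all $2^\ell=d^{O(1)}$ seeds, and counting then finds $(i,\tau)$ and $I_j$.

Interpolation in (5.1) gives circuits for the $E_k$. Further queries find each $r$ and the non-root $(a,\beta)$. The constants $f(b)$, $g_u(a)$ and $E_r(a,\beta)$ are obtained by evaluating these circuits. Every queried circuit has size $\mathrm{poly}(d,|C|)$ and computes a polynomial of degree at most $d^7$. Steps 3 and 4 are explicit, so the total time is $\mathrm{poly}(d,|C|)$.

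Under the additional hypotheses, each level of $\Gamma_m$ has depth $O(\log^2d)$, and Step 4 multiplies the depth by $O(\log d)$. The procedure does field arithmetic only to compute curve points and interpolation coefficients, to evaluate the circuits just listed, and to invert constants. These tasks form $O(m)$ parallel stages of $O(\mathrm{depth}(C)+\log^2d)$ rounds each. The searches need only copying and PIT queries. This proves Theorem 5.1. ∎

## 6 A targeted version of the hitting set

The following statement is unconditional and applies to each field and each input separately.

**Theorem 6.1.** *For all $K\ge1$ and $\varepsilon>0$ there is an integer $\rho\ge1/\varepsilon$ with the following property. Let $\{N_n\}$ be strongly uniform, of size at most $n^K$ and depth $\Delta(n)$. Then there are:*

1. *a uniform family $\{\mathsf{Test}_s\}$ of networks of polynomial size, and*
2. *an $(n+\Delta(n))n^\varepsilon$-time-uniform family $\{R_n\}$ of networks with PIT gates of fan-in at most $n^\varepsilon$,*

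*such that the following holds for all large $s$ and $n=s^\rho$. Let $\mathbb F$ have characteristic zero or at most $2^s$ elements. Let $\Lambda\in\mathbb F^s$ and $x=(\Lambda,0^{n-s})$. If $\mathsf{Test}_s(\Lambda)$ does not correctly decide whether $U_s(\cdot,\Lambda)=0$, then $R_n(x)=N_n(x)$.*

*If only characteristic zero is considered, $R_n$ can be taken to have degree $2^{O(\Delta(n)\log^4n)}$.*

*Proof.* We may assume $\varepsilon\le1$. Let $c'\ge1$ be an absolute constant, specified below, and fix a rational $0<\eta\le\varepsilon/(4c')$. Let $h$ be the largest power of two that is at most $n^\eta$, and put
$$d=h^2,\qquad m_0=\lceil3K/\eta\rceil,\qquad m=4m_0,\qquad\rho=\lceil m^2/\eta\rceil.$$
For large $s$ we have $h^{m_0}\ge4W^2$, $m\le d$, and $s^{m^2}\le n^\eta\le d$. So the parameter conditions of Sections 4 and 5 hold. If $|\mathbb F|<d^8$, both networks work in the same extension field, as in Section 3.3. This does not change $N_n(x)$. Put $D=U_s(\cdot,\Lambda)$.

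**The test.** Compute all tables of Lemma 4.1 explicitly. By evaluation on $G_d^m$ and interpolation, compute the coefficients of every polynomial $F$ in the decomposition of $N_n(x)$. Evaluate $D$ on every set $\mathcal H(F)$, and answer "nonzero" exactly when some value is nonzero. The time is $\mathrm{poly}(n,d^m)=\mathrm{poly}(s)$.

If the test errs, then $D$ is nonzero and vanishes on every $\mathcal H(F)$. Theorem 5.1 then lets us *compress* any circuit for any such $F$ to size $d^c$.

**The reconstruction.** The network $R_n$ reads $\Lambda$ from its first $s$ inputs. It follows Lemma 4.1, representing each table $X$ by a circuit for $\widehat X$ of size $d^{O(1)}$. The table $\mathrm{val}_0$ has at most $s+2$ nonzero entries, so Lagrange interpolation gives its circuit directly. The all-ones table has extension $1$. The operations are implemented as follows.

* For (B), build a circuit for $F_0$ from those for $\widehat X$ and $\widehat Y$, and compress it. For $k=0,\dots,3m_0-1$, build a circuit for $F_{k+1}$ from $h$ copies of the compressed circuit for $F_k$, and compress it.
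* For (L), combine the two circuits and compress.
* For (F), determine the index one coordinate at a time. A restriction of $\widehat X$ has individual degree below $h$, so it is zero exactly when the corresponding entries of $X$ all vanish. Thus $m_0h$ queries find the first nonzero entry, and one evaluation gives its value.

After the last layer, evaluate $\widehat{\mathrm{val}}_\Delta$ at the first $n$ indices. By induction on the operations, the result is $N_n(x)$ whenever the test errs.

**Complexity.** Compression resets the circuit size to $d^c$ each time. Every factor that depends on $K$, on $\varepsilon$, or on the size of the wiring formula is eventually smaller than $d$. A $p$-th root is needed only when $p\le s$, and it costs $d^{O(1)}$.

Hence there is an absolute constant $c'$ such that the initialization, the processing of one layer, and one final evaluation are each done by a network printable in time $d^{c'}\le n^{\varepsilon/2}$. The layer network receives the layer number in binary. Printing $\Delta$ copies of it and $n$ evaluators, with shifted gate names, takes time
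$$(n+\Delta)\,n^{\varepsilon/2}\,\mathrm{polylog}(n)\le(n+\Delta)\,n^\varepsilon.$$
Each PIT gate lies within one copy, so its fan-in is at most $n^\varepsilon$. At lengths that are not $\rho$-th powers, print a trivial network.

In characteristic zero, omit the branches that handle finite fields. All circuits that arise have depth $O(\log^3n)$, and each layer uses $O(\log n)$ compressions. The total number of rounds is $O(\Delta\log^4n)$, which gives the degree bound. ∎

## 7 Proofs of the main results

The exponents $k$ and $\varepsilon$ below are rational.

### 7.1 Necessity

We refine the diagonalization of [AKT25], keeping track of depth and of strong uniformity.

**Theorem 7.1.** *Let $\mathcal K$ be as in Section 3.*

* ***Assumption:*** *A uniform family of networks of polynomial size solves PIT over $\mathcal K$.*
* ***Conclusion:*** *There is a constant $c_0$ such that, for all $k\ge1$ and $0<\varepsilon\le k$, some strongly uniform family of polynomial size and depth $O(n^{k+c_0\varepsilon})$ is $(n^k,n^\varepsilon)$-hard over $\mathcal K$.*

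*Proof.* We use two standard networks.

The first is the tableau of a fixed multitape machine that runs for $t$ steps. It has depth $O(t\log t)$.

The second evaluates a described network of at most $t$ gates in $t$ stages. Each stage fetches its operands through balanced trees of selection gates, applies every gate type, and selects the specified result. It also has depth $O(t\log t)$.

Use blocks whose sizes are powers of two, and carry values forward by copy gates. In both networks, the wiring is then determined by comparisons, shifts and additions on fields of the gate names. So it has formulas of size $\mathrm{polylog}(t)$, printable in that time. This remains true when the networks are nested a constant number of times.

For each $i\le n$ in parallel, $N_n$ runs a tableau that simulates the $i$-th Turing machine on length $n$, allowing $n^{k+\varepsilon}$ steps for the simulation. It feeds the printed network and the input $x$ to an evaluator with $n^k$ stages.

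Each stage also contains a solver for PIT gates of fan-in at most $n^\varepsilon$. The solver is a tableau that prints the encoding conversion and the assumed PIT network, followed by a second evaluator. We use the PIT network for a length that is at least $n^\varepsilon$ and polynomial in $n^\varepsilon$. The solver thus has depth $n^{O(\varepsilon)}$ and is correct over $\mathcal K_{n^\varepsilon}$.

The $i$-th output of $N_n$ is one plus the $i$-th output of the $i$-th simulated network, or zero if the simulation fails. The family is strongly uniform, of polynomial size and depth $n^{k+O(\varepsilon)}$. Any fixed $n^k$-time machine with index $i$ is simulated completely for all large $n$. If its PIT gates have fan-in at most $n^\varepsilon$, its network disagrees with $N_n$ in coordinate $i$ on every input. ∎

### 7.2 Sufficiency

**Theorem 7.2.** *Let $\mathcal K$ be as in Section 3, let $\varepsilon>0$, and let $k\ge1+\varepsilon$.*

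* ***Assumption:*** *Some strongly uniform family of networks of polynomial size and depth $O(n^{k-\varepsilon})$ is $(n^k,n^\varepsilon)$-hard over $\mathcal K$.*
* ***Conclusion:*** *A uniform family of networks of polynomial size solves PIT over $\mathcal K$.*

*If all fields in $\mathcal K$ have characteristic zero and the depth is $\Delta(n)$, hardness is needed only against networks of degree $2^{O(\Delta(n)\log^4n)}$.*

*Proof.* Apply Theorem 6.1 with $\varepsilon/2$. The networks $R_n$ are printed in time $O(n^{k-\varepsilon/2})$, and their PIT gates have fan-in at most $n^\varepsilon$. For $n=s^\rho$ we have $s\le n^\varepsilon$, so $\mathcal K_s\subseteq\mathcal K_{n^\varepsilon}$.

By hardness, for all large $s$ there is no $\mathbb F\in\mathcal K_s$ and no $x\in\mathbb F^n$ with $R_n(x)=N_n(x)$. Hence $\mathsf{Test}_s$ is correct for all large $s$. The finitely many remaining lengths are handled by evaluation on a full grid. ∎

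**Remark 7.3** (the conventions of [AKT25]).

1. *Degree.* The depth reduction in [AKT25, Appendix A.5] turns strongly uniform circuits of polynomial size and degree into strongly uniform circuits of depth $O(\log^2n)$. For these, in characteristic zero, our adversary has degree $2^{O(\log^6n)}$. So their quasipolynomial degree bound is retained.

2. *Constants.* Their hard circuits may contain a table of constants. Layer $0$ is then specified by a uniform circuit $\Psi$ of size and degree $n\cdot\mathrm{polylog}(n)$. To cover this case, take $h\approx n^2$ in Theorem 6.1. Obtain $\widehat{\mathrm{val}}_0$ by summing $\mathrm{eq}(z,v)\Psi(x,\mathrm{bits}(v))$, which has degree below $d$, as in Section 4.2. The adversary then has size $n^{k_0}$ for an absolute constant $k_0$, and its machine must also print $\Psi$.

3. *Growing fields.* By Theorem 6.1, an instance of length $s$ over $\mathbb F$ uses hardness only over that same field, at length $s^\rho$. The formal finite-field theorem of [AKT25] lets the hard family depend on how the fields are indexed by input lengths. Our proof allows this when the exponent $K$ is bounded independently of the indexing, as it is for the single family in their informal statement.

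### 7.3 Black-box identity testing

Here explicitness is measured in field operations, and we assume that distinct field elements can be listed efficiently.

**Theorem 7.4.** *Let $\mathbb F$ be a perfect field, and let $k\in\mathbb N$ and $\delta>0$ be constants.*

* ***Assumption:*** *There are $k$-variate polynomials $P_e$ of degree at most $e$, whose coefficients are computable in time $\mathrm{poly}(e)$, such that $P_e$ requires circuits of size $e^\delta$ over $\mathbb F$ for all large $e$.*
* ***Conclusion:*** *In time $\mathrm{poly}(s)$ one can compute a hitting set for $s$-variate circuits of size and degree at most $s$. If $\mathbb F$ is finite, its points lie in an extension of degree $O(\log s)$.*

*Proof.* We may assume that $s$ is large. Fix an integer $\kappa>2c/\delta$ and put $m=k\kappa$. Let $b$ be the least power of two with $b\ge s^{m^2}$, and put $d=b^2$ and $e=b^\kappa-1$.

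Writing exponents in base $b$ gives an $m$-variate polynomial $f$, of individual degree below $b$, such that
$$P_e(x)=f\bigl((x_i^{b^j})_{i\in[k],\,0\le j<\kappa}\bigr).$$
We have $\deg f<mb\le d$ and $q^{m^2}\le d$. If $|\mathbb F|<d^8$, pass to an extension of size between $d^8$ and $d^{16}$. Output $\mathcal H(f)$, which takes time $d^{O(m)}=\mathrm{poly}(s)$.

Suppose a nonzero circuit of size and degree at most $s$ vanishes on $\mathcal H(f)$. By Theorem 5.1, $f$ has a circuit of size $b^{2c}$. Simulating the extension coordinatewise and substituting the powers $x_i^{b^j}$ gives a circuit for $P_e$ over $\mathbb F$ of size $b^{2c}\,\mathrm{polylog}(b)$. For large $s$ this is less than $e^\delta$, a contradiction. ∎

## 8 Open problems

**Problem 8.1.** Remove the depth bound from Theorem 7.2. Together with Theorem 7.1, this would give an exact equivalence.

**Problem 8.2.** Make hardness against networks of polynomial degree sufficient. This question from [AKT25] remains open, since our degree bounds multiply from one layer to the next.

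**Problem 8.3.** Remove the condition $q^{m^2}\le d$ from Theorem 5.1. It is used only to handle $p$-th powers.
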